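# The Two-Boson Bound State of the (1+1)-dimensional Massive sine-Gordon Field Theory beyond the Gaussian Approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the vacuum, one-particle and two-particle states of the continuum massive sine-Gordon theory without approximation. For every $0<\beta^2<4\pi$ and every positive strength of the cosine interaction, we prove that the theory contains an even particle strictly lighter than two elementary bosons. The Gaussian wave-functional approach predicts this bound state. The proof uses no small parameter. It rests on a positivity property of two copies of the field, and on the fact that the forward matrix elements of the boson cannot be those of a free particle.

## I. INTRODUCTION

Adding a mass term to the sine-Gordon Lagrangian gives the massive sine-Gordon field theory (MsGFT),

$$\mathcal L=\tfrac12\partial_\mu\phi\,\partial^\mu\phi-\tfrac12m_0^2\phi^2+z:\!\cos\beta\phi\!:\,,\qquad z=m^2/\beta^2 .\tag{1}$$

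We normal-order at mass $m_0$. Any other choice multiplies $m^2$ by a positive constant. The MsGFT is the bosonic form of the massive Thirring–Schwinger model, and its Euclidean version describes a two-component Yukawa gas [1–4].

Lu [5] treated Eq. (1) by the Gaussian wave-functional approach and found a two-boson bound state above the symmetric vacuum for every $m^2>0$. Mass perturbation theory gives such a state in the Schwinger model [4,6]. Neither calculation controls its error.

On the rigorous side, the infinite-volume theory exists for $\beta^2<4\pi$ and all $m^2>0$ [1,3]. Fröhlich and Seiler analyzed its particle structure for small $m^2/m_0^2$ [2]. Recent work extends the construction and the log-Sobolev inequality to larger $\beta$ [7]. Dimock and Eckmann established a bound state in the weakly coupled $\lambda(\phi^6-\phi^4)$ model [8], while correlation inequalities exclude even bound states in single-phase $\phi^4$ theory [9]. We know of no existence proof for a bound state of the MsGFT that works without a small parameter. We give one here.

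**Theorem.** *Let $m_0>0$, $m^2>0$ and $0<\beta^2<4\pi$. The Euclidean measures of Eq. (1) on square tori converge as the side tends to infinity. The limit defines a Wightman theory with a unique vacuum $\Omega$, invariant under $\phi\to-\phi$, and with a mass gap $0<M<\infty$.*

*(a) The mass spectrum in $(0,2M)$ consists of isolated points, each belonging to finitely many particle species. The field $\phi$ creates an odd particle of mass $M$.*

*(b) There is an even particle, created from $\Omega$ by a product of two fields, whose mass satisfies*

$$M\le M_b<2M .\tag{2}$$

The main result is the strict inequality in Eq. (2). The mechanism is as follows. Ginibre's duplication of variables [10] shows that the truncated four-point function is a positive quadratic form; see Ref. [11] for the analogous fact about lattice Gaussians. The Schwarz inequality for this form makes two slow bosons attract, much as two replicas of a directed polymer do [12]. In one space dimension they then bind, unless a whole family of forward matrix elements vanishes. We exclude that possibility by using external sources to switch off the interaction in a small disc.

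This argument needs an isolated boson at every coupling, so we first prove the gap and part (a). There we use two methods developed for other models. One is the doubling argument for torus partition functions [13]. The other counts states on circles of lengths $L$ and $2L$, as was done for the Ising field in Ref. [14]; see also Ref. [15] for an isolated pole in the $O(3)$ model. We prove all the estimates these methods require for the MsGFT.

Section II treats the vacuum. Section III proves part (a), and Section IV proves part (b). Section V discusses the scope of the result.

## II. VACUUM STRUCTURE AND MASS GAP

We first collect the finite-volume estimates and then derive the gap. Put $\alpha=\beta^2/4\pi\in(0,1)$. Positive constants $C,c$ may depend on $m_0,z,\beta$, but not on the volume unless stated. Points are written $x=(t,y)$, and $\langle F;G\rangle$ denotes a covariance.

### A. Finite volume

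Let $G_0$ be the kernel of $(-\nabla^2+m_0^2)^{-1}$ on the plane. Normal ordering always refers to $G_0$. Write

$$W(\rho)=\int\rho:\!e^{i\beta\phi}\!:,\qquad V_D=z\,\mathrm{Re}\,W(1_D),\qquad (f,g)_1=\int(\nabla f\cdot\nabla g+m_0^2fg).$$

The measure on a flat torus is the free measure with the normalized weight $e^V$, where $V$ is the interaction on the whole torus.

We call $h$ *harmonic* if $\nabla^2h=m_0^2h$. A *band* is a time interval times the spatial circle. Let $D$ be a disc or a band. Given the field outside $D$, the free field inside is the harmonic extension $h_D$ of the boundary values plus an independent Dirichlet field of covariance $G_D$.

For any harmonic $h$, let $E^0_{D,h}$ be the Gaussian expectation with mean $h$ and covariance $G_D$. Let $E_{D,h}$ include the normalized weight $e^{V_D}$. Then $E_{D,h_D}$ is the conditional expectation of the interacting field.

**Lemma 1.** *If $D$ is a disc of radius $r\le1$, then for all harmonic $h$ and even $n$,*

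$$\big(E^0_{D,h}|W(\rho)|^n\big)^{1/n}\le Cn^{\alpha/2}r^{2-\alpha}\|\rho\|_\infty,\qquad \operatorname{supp}\rho\subset \bar D.\tag{3}$$

*For a band or a torus the bound holds with $Cr^{2-\alpha}$ replaced by a constant depending on the domain.*

*Proof.* We use the electrostatic method of Ref. [16]. The moment is at most $\|\rho\|_\infty^n\int_{D^n}e^{-\beta^2\mathcal E/2}$, where $q_i=\pm1$ and

$$\mathcal E=\sum_{i\ne j}q_iq_jG_D(x_i,x_j)+\sum_i(G_D-G_0)(x_i,x_i).$$

Let $2r_i$ be the distance from $x_i$ to the nearest other point or to $\partial D$. On a band or torus, also cap $r_i$ by a small constant; this changes it by a bounded factor.

Spread each charge over the circle of radius $r_i$ and divide it by the Bessel function $I_0(m_0r_i)$. By the mean-value property, $\mathcal E$ is unchanged. Adding the $G_0$ self-energies, each at most $(2\pi)^{-1}\log(1/r_i)+C$, gives a nonnegative $G_D$-energy. Hence $e^{-\beta^2\mathcal E/2}\le C^n\prod r_i^{-\alpha}$.

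By scaling, it suffices to integrate this bound over a fixed domain. The circles bound disjoint discs, so $1\le C^ne^{-n\sum r_i^2}$. Join each point to its nearest point or to the boundary. Almost everywhere, the only cycles of this graph are mutual pairs.

There are at most $C^nn^{n-k-b}$ graphs with $k$ pairs and $b$ points joined to the boundary. Integrate from the leaves inward, with the Gaussian factor inserted. A pair contributes $Cn^{\alpha-1}$, a point joined to the boundary $Cn^{(\alpha-1)/2}$, and any other point $Cn^{\alpha/2-1}$. The total is at most $C^nn^{(\alpha n-b)/2}$. Summing over $k,b$ gives Eq. (3). ∎

Thus $W(\rho)$ has all exponential moments. On discs of radius at most one, Jensen's and Hölder's inequalities transfer these bounds to $E_{D,h}$, uniformly in $h$. In particular, the $L^p$ norm of $W(\rho)$ under $E_{D,h}$ is at most $C_pr^{2-\alpha}\|\rho\|_\infty$.

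We use the standard Feynman–Kac description on a circle of length $L$ [17]. On the infinite cylinder, the sharp-time fields $\phi_t$ form a stationary reversible Markov process with law $\nu$ and semigroup $e^{-tH_L}$. This semigroup is trace class, because torus partition functions are finite. Its kernel is positive, so the ground state $1$ is simple.

Consider a torus of height $T$, glued with a spatial shift $a$. If $A$ is a bounded function of a band of height $r<T$, then

$$\langle A\rangle=\frac{\operatorname{Tr}\big(\hat A\,e^{-(T-r)H_L}e^{iaP}\big)}{\operatorname{Tr}\big(e^{-TH_L}e^{iaP}\big)},\qquad\|\hat A\|\le\|A\|_\infty.\tag{4}$$

Here $P$ is the momentum and $\hat A$ is the transfer operator of the band with $A$ inserted.

Set $s(L,T)=\operatorname{Tr}e^{-TH_L}-1$. With $e_L$ the vacuum energy, including the free Casimir energy, the partition function is

$$Z(L,T)=e^{-Te_L}\big(1+s(L,T)\big)=Z(T,L).\tag{5}$$

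### B. Correlation inequalities

Let $\phi'$ be an independent copy of $\phi$, and put $u=(\phi+\phi')/\sqrt2$ and $v=(\phi-\phi')/\sqrt2$.

For a band $S=\{a<t<b\}$ of height at least 4, let $d(x)=\min(1,\operatorname{dist}(x,\partial S))$. Let $\mathcal H_S$ be the separable Banach space of harmonic functions on $S$ with norm $\|h\|=\int_S|h|d^{-\alpha}$. The extension $h_S$ belongs to it, since the free variance of $h_S(x)$ is $O(\log(2/d))$.

Put $I(h)=\int_Sh\,d^{-\alpha}$ and $\Phi_t=\int\phi(t,y)dy$. Solving for the spatial average of $h_S$ gives

$$I(h_S)=c_S(\Phi_a+\Phi_b),\qquad0<c_S\le C.\tag{6}$$

The constant is uniform in the height because $m_0>0$.

**Lemma 2.** *The following hold on rectangular tori and on the infinite cylinder.*

*(i) For real $f$, $\langle e^{\phi(f)}\rangle$ is at most its free value.*

*(ii) $\langle\overline{F(u)}F(v)\rangle\ge0$ for square-integrable $F$.*

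*(iii) Increasing, continuous, square-integrable functions of harmonic extensions have nonnegative covariance.*

*(iv) Let $\Psi$ be bounded and continuous on $\mathcal H_S\times\mathcal H_{S'}$, with*

$$|\Psi(h,k)-\Psi(\tilde h,k)-\Psi(h,\tilde k)+\Psi(\tilde h,\tilde k)|\le\|h-\tilde h\|\,\|k-\tilde k\|.$$

*If $h'_S$ is an independent copy of $h_S$, then*

$$|\langle\Psi(h_S,h_{S'})\rangle-\langle\Psi(h'_S,h_{S'})\rangle|\le\langle I(h_S);I(h_{S'})\rangle.\tag{7}$$

Parts (i) and (iii) are familiar [3,17]. Part (iv) extends Newman's covariance inequality [18] to functions that are not products.

*Proof.* It suffices to treat tori and then let $T\to\infty$.

For (i), shift the Gaussian field to remove the source, and expand in $z$. The shift only inserts phases into the positive integrands of the partition function.

For the other parts, take nested, uniformly acute triangulations of mesh $\epsilon\to0$. Let $\phi_\epsilon$ be the $(\cdot,\cdot)_1$-orthogonal projection of the free field onto the piecewise linear functions. Then

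$$V_\epsilon:=E^0[V|\phi_\epsilon]=z\int c_\epsilon\cos\beta\phi_\epsilon,\qquad c_\epsilon(x)=\mathrm{const}\cdot e^{\beta^2\operatorname{Var}\phi_\epsilon(x)/2}>0.$$

Martingale convergence and Lemma 1 give $e^{V_\epsilon}\to e^V$ in every $L^p$ of the free measure. The harmonic extensions converge as $\mathcal H_S$-valued martingales.

In the free measure, $u$ and $v$ are independent and identically distributed. Moreover,

$$V_\epsilon(\phi)+V_\epsilon(\phi')=2z\int c_\epsilon\cos(\beta u_\epsilon/\sqrt2)\cos(\beta v_\epsilon/\sqrt2).$$

Expanding the exponential writes the expectation in (ii) as a sum of integrals of squared moduli. Their coefficients are positive because $z>0$.

Next, a piecewise linear function $f$ differs at any point from its average over the surrounding $\epsilon$-disc by at most $C\|\nabla f\|_2$. Hence

$$\operatorname{Var}\phi_\epsilon(x)=\sup_f\frac{f(x)^2}{(f,f)_1}\le\Big(\frac1{2\pi}+o(1)\Big)\log\frac1\epsilon.$$

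The mixed derivative of the action in two neighboring nodal values is therefore at most $-c+C\epsilon^2+\epsilon^{2-\alpha-o(1)}$. The term $-c$ comes from acuteness. This is negative for small $\epsilon$, and the other mixed derivatives vanish.

The nodal density is thus log-supermodular, and so are its marginals [19]. Successive conditional quantiles express the nodal values as increasing functions of independent variables $U_1,\dots,U_N$. This gives (iii).

For (iv), replace the $U_i$ one at a time by independent copies $U_i'$, in the first argument of $\Psi$ only. Symmetrize the $i$th increment under $U_i\leftrightarrow U_i'$. It becomes half the expectation of a mixed difference of $\Psi$. Both $h-\tilde h$ and $k-\tilde k$ have the sign of $U_i-U_i'$, so

$$\|h-\tilde h\|\,\|k-\tilde k\|=I(h-\tilde h)\,I(k-\tilde k).$$

Each increment is therefore bounded by the corresponding increment for the function $I(h)I(k)$. These sum to the covariance in Eq. (7). Finally let $\epsilon\to0$. ∎

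### C. Dependence on boundary values

**Lemma 3.** *Let $h,h'\in\mathcal H_S$ and $\delta=h'-h$. Let $\pi,\pi'$ be the laws, under $E_{S,h}$ and $E_{S,h'}$, of the field at distance at least one from $\partial S$. Their total variation distance and relative entropy satisfy*

$$\mathrm{TV}(\pi,\pi')\le C\|\delta\|,\qquad \mathrm{Ent}(\pi'|\pi)\le C\Big(\|\delta\|+\int_{d\ge1/4}\delta^2\Big)\le C(\|\delta\|+\|\delta\|^2).\tag{8}$$

*Proof.* Cover $S$ by discs $Q$ of radius $r_Q$ comparable to $d$, whose doubles lie in $S$ and have bounded overlap. Condition on the exterior of each disc and apply Lemma 1. For bounded $\rho$ and any boundary values,

$$E_{S,h}|W(\rho)|\le C\sum_Qr_Q^{2-\alpha}\sup_Q|\rho|.\tag{9}$$

If $|\rho|\le|\delta|$, interior estimates for harmonic functions bound the right side by $C\|\delta\|$.

Let $\chi$ be a smooth cutoff in time, equal to 1 for $d\le1/2$ and to 0 for $d=1$. Put $w=(1-\chi)\delta$. Interior estimates also give $(w,w)_1\le C\int_{d\ge1/4}\delta^2\le C\|\delta\|^2$. By Gaussian integration by parts,

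$$E_{S,h}\big[(\phi-h,w)_1+\beta z\,\mathrm{Im}\,W(w)\big]^2=(w,w)_1+\beta^2z\,\mathrm{Re}\,E_{S,h}W(w^2).$$

Together with Eq. (9), this gives $E_{S,h}|(\phi-h,w)_1|\le C\|\delta\|$, and likewise for $h'$.

Write $E=E_{S,h}$. Let $E'$ be the expectation for $\phi-\chi\delta$ under $E_{S,h'}$. This subtraction does not change the field where $d=1$. The density of $E'$ relative to $E$ is proportional to $e^U$, with

$$U=(\phi-h,w)_1+V_S(\phi+\chi\delta)-V_S(\phi).$$

The preceding bounds give $E|U|\le C\|\delta\|$ and $E'|U|\le C\|\delta\|+(w,w)_1$.

By Jensen's inequality, $EU\le\log Ee^U\le E'U$. Hence the entropy is at most $E'U-EU$. The total variation distance is at most the smaller of $1$ and $E|U-\log Ee^U|$. This proves Eq. (8). ∎

### D. The gap on a circle

**Lemma 4.** *$s(L,L/2)\to0$ as $L\to\infty$.*

*Proof.* Work on the torus with $T=L/2$. By its spectral representation, $\gamma(t)=\langle\Phi_0\Phi_t\rangle$ is nonnegative, convex, and symmetric about $T/2$. Lemma 2(i) gives $\int_0^T\gamma\le L/m_0^2$. Hence

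$$\gamma(t)\le CL/t,\qquad0<t\le T/2.\tag{10}$$

Put $\xi=\phi_0$ and $\eta=\phi_{T/2}$, and let $\xi'$ be an independent copy of $\xi$. We show that $\langle F(\xi,\eta)\rangle-\langle F(\xi',\eta)\rangle\to0$, uniformly over $0\le F\le1$.

Let $S_n=\{n<t<T-n\}$ and $F_n(\xi,h)=E_{S_n,h}F(\xi,\eta)$, with $\xi$ held fixed. Both $F_n(\xi,h_{S_n})$ and $F_n(\xi',h_{S_n})$ are martingales in $n$ with values in $[0,1]$.

Let $\sigma_n(\xi,h)^2$ be the variance of $F_{n+2}(\xi,h_{S_{n+2}})$ under $E_{S_n,h}$. Martingale increments are orthogonal, so some $n\in[T/8,T/4]$ satisfies

$$\langle\sigma_n(\xi,h_{S_n})^2\rangle+\langle\sigma_n(\xi',h_{S_n})^2\rangle\le C/T.\tag{11}$$

Fix $K>1$, and suppose $\|h-h'\|\le K$. By Eq. (8) and the inequality $1-\mathrm{TV}\ge\frac12e^{-\mathrm{Ent}}$, the two laws of $h_{S_{n+2}}$ dominate a common measure of mass $c_K>0$. Apply the triangle inequality in $L^2$ of that measure, and put $r=c_K^{-1/2}\sigma_n$. We obtain

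$$|F_n(\xi,h)-F_n(\xi,h')|\le r(\xi,h)+r(\xi,h')+\|h-h'\|/K.$$

This also holds, trivially, when $\|h-h'\|>K$. Consequently the function

$$\tilde F(\xi,h)=\min\Big\{1,\ \inf_{h'}\big[F_n(\xi,h')+r(\xi,h')+\|h-h'\|/K\big]\Big\}$$

is $K^{-1}$-Lipschitz in $h$ and satisfies $|\tilde F-F_n|\le r$. It is measurable because, by continuity, the infimum can be restricted to a countable dense set.

Let $S=\{|t|<2\}$ and $\Psi(k,h)=E_{S,k}\tilde F(\phi_0,h)$. By Lemma 3, $K\Psi/C$ satisfies the hypothesis of Lemma 2(iv). By Eqs. (6) and (10), the covariance in Eq. (7) is bounded. With Eq. (11), this gives

$$|\langle F(\xi,\eta)\rangle-\langle F(\xi',\eta)\rangle|\le C/K+C_KT^{-1/2}.$$

Let $L\to\infty$ and then $K\to\infty$. The total variation distance $\varepsilon_L$ between the joint law of $(\xi,\eta)$ and the product of its marginals tends to zero.

Finally, let $p_t$ be the kernel of $e^{-tH_L}$ relative to $\nu$. The joint density of $(\xi,\eta)$ is $p_{T/2}^2/(1+s)$. Call its marginal density $q$. The Hellinger affinity of the joint law and the product is at least $1-\varepsilon_L$, so

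$$1-\varepsilon_L\le(1+s)^{-1/2}\big(\sqrt q,e^{-TH_L/2}\sqrt q\big)\le(1+s)^{-1/2}.$$

Hence $s\to0$. ∎

We now apply the doubling argument of Ref. [13]. Set $\Delta(L,T)=2\log Z(L,T)-\log Z(L,2T)$. With $s=s(L,T)$, we have $s(L,2T)\le\min(s,s^2)$, and therefore

$$\log(1+s)\le\Delta\le2s,\qquad|\Delta-2s|\le2s^2.\tag{12}$$

The symmetry in Eq. (5) gives

$$\Delta(2L,T)-2\Delta(L,T)=\Delta(2T,L)-2\Delta(T,L).\tag{13}$$

Put $a(T)=s(2T,T)$ and take $L=2T$ in Eq. (13). This yields $\Delta(4T,T)\le4a+2a^2$. For small $a$, it follows that $s(4T,T)\le5a$ and $a(2T)\le25a(T)^2$. Lemma 4 then implies $a(T)\le e^{-cT}$ for all large $T$.

For large $L$ and $T\ge L/2$, we obtain $s(L,T)\le a(L/2)^{2T/L}\le e^{-cT}$. In particular, the first excited energy satisfies $E_1(L)\ge c$. Equation (13) now gives, for large $T\le L$,

$$|\Delta(2L,T)-2\Delta(L,T)|\le4e^{-cL}.\tag{14}$$

Iterating from a circumference in $[T,2T)$ yields, for all large $L$ and $T$,

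$$\log\big(1+s(L,T)\big)\le Le^{-cT}.\tag{15}$$

### E. Infinite volume

Apply Eqs. (4) and (15) in both directions on the tori $L\times L'$ with $L\le L'\le2L$. It follows that the square-torus measures converge locally in total variation. From now on, an expectation without a subscript refers to the limit. If $A$ is bounded and depends on a square of side $2L/3$, then

$$|\langle A\rangle_{L\times L}-\langle A\rangle|+|\langle A\rangle_{L\times\infty}-\langle A\rangle|\le Ce^{-cL}\|A\|_\infty.\tag{16}$$

The limit inherits translation and reflection invariance, reflection positivity, the symmetry $\phi\to-\phi$, the conditional laws in discs, and Lemma 2(i),(ii).

To obtain rotations, view the same square torus along the direction $(3,4)$. It is then a cylinder of circumference $5L$ and height $L/5$, glued with a shift. Equations (4), (15) and (16) show that the limit is invariant under rotation through $\arccos(3/5)$. This angle is an irrational multiple of $\pi$. Lemma 2(i) provides the continuity needed to pass to all rotations.

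Osterwalder–Schrader reconstruction [17] now gives a Wightman theory with Hamiltonian $H$. The spectral bound on circles passes to the limit by Eq. (16). Thus the vacuum is unique, and its gap satisfies

$$M\ge\limsup_{L\to\infty}E_1(L)>0.\tag{17}$$

For observables separated by a strip of width $r$,

$$|\langle F;G\rangle|\le e^{-Mr}\|F\|_2\|G\|_2.\tag{18}$$

This settles the vacuum. We turn to its lowest excitations.

## III. THE BOSON AND THE SPECTRUM BELOW THRESHOLD

We prove part (a) by comparing the plane with circles. First we must check that a circle has no low-lying state that disappears in the limit.

### A. The mass of the boson

Let $M_\phi$ be the bottom of the Källén–Lehmann measure of $\phi$. Lemma 2(i) excludes contact terms. The field is nonzero, since its law is locally equivalent to the free law. Hence $M\le M_\phi<\infty$.

**Lemma 5.** *$E_1(L)\to M=M_\phi$.*

*Proof.* In this proof, expectations refer to the cylinder. By Eq. (17), $E_1=E_1(L)$ is bounded. Let $\psi$ be a real normalized eigenfunction with this energy. We claim that

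$$\|\psi\|_{L^1(\nu)}\ge e^{-CL^{3/4}}.\tag{19}$$

Let $S=\{|t|<2\}$. Let $Q$ be the cylinder measure weighted by $|\psi(\phi_{-2})\psi(\phi_2)|/N$, where

$$N=\big\|e^{-2H_L}|\psi|\big\|_2^2\ge e^{-4E_1}.$$

For a function $J\ge0$ of $h_S$, let $J_1,J_2,\dots$ be its copies in consecutive bands, alternately reflected in time. Then

$$E_QJ\le e^{4E_1}\|\hat J\|\le e^{4E_1}\limsup_{n\to\infty}\Big\langle\prod_{j=1}^{2n}J_j\Big\rangle^{1/2n}.\tag{20}$$

For the second inequality, truncate $J$ and take a bounded unit vector $f$. The spectral theorem and positivity of the kernel give

$$\|\hat J^*f\|^{2n}\le(f,(\hat J\hat J^*)^nf)\le\|f\|_\infty^2(1,(\hat J\hat J^*)^n1).$$

Now let $F$ be bounded, centered and 1-Lipschitz on $\mathcal H_S$. The sums $U_\pm=\frac12\sum_{j\le2n}(I_j\pm F_j)$ are increasing and centered. For $\lambda>0$, Lemma 2(iii), Jensen's inequality and Lemma 2(i) give

$$\langle e^{\lambda\sum F_j}\rangle\le\langle e^{\lambda U_+}\rangle\langle e^{-\lambda U_-}\rangle\le\langle e^{\lambda\sum I_j}\rangle\langle e^{-\lambda\sum I_j}\rangle\le e^{C\lambda^2Ln}.$$

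Take $J=e^{\lambda F}$ and $\lambda=L^{-1/2}$ in Eq. (20). It follows that $E_QF\le C\sqrt L$. By Kantorovich duality, the laws of $h_S$ under $Q$ and under the cylinder measure have a coupling whose difference $\delta$ satisfies $E\|\delta\|\le C\sqrt L$.

Next take $J=e^{\pm h_S(x)}$ with $d(x)\ge1/4$. Equation (20) and Lemma 2(i) bound the third moment of $|h_S(x)|$ under both measures. Therefore

$$E\int_{d\ge1/4}\delta^2\le(E\|\delta\|)^{1/2}\Big(E\int_{d\ge1/4}|\delta|^3\Big)^{1/2}\le CL^{3/4}.$$

Both measures have the conditional expectations $E_{S,h}$. By Lemma 3 and joint convexity of entropy, the $Q$-law of $\phi_0$ has entropy at most $CL^{3/4}$ relative to $\nu$. Its density is $q=(e^{-2H_L}|\psi|)^2/N$. Jensen's inequality gives

$$N^{-1/2}\|\psi\|_1=\int\sqrt q\,d\nu\ge\exp\Big(-\tfrac12\int q\log q\,d\nu\Big).$$

This proves Eq. (19).

Apply Lemmas 2(iv) and 3 to $\operatorname{sgn}\psi(\phi_0)$ and $\operatorname{sgn}\psi(\phi_t)$. With $\gamma(t)=\langle\Phi_0\Phi_t\rangle$ and $8\le t\le L/2$, we obtain

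$$e^{-E_1t}\|\psi\|_1^2\le C\gamma(t-4)\le CL^2\big(e^{-M_\phi t}+e^{-cL}\big).$$

For the last step, use the monotonicity of $\gamma$ to average both times over unit intervals, and split the circle into unit pieces. Each resulting covariance is compared with the plane by Eq. (16), with Lemma 2(i) controlling the unbounded fields.

Taking $t=L^{7/8}$ gives $\liminf E_1\ge M_\phi$. Together with Eq. (17), this proves the lemma. ∎

### B. Counting states

Let $N_L(E)$ count the eigenvalues of $H_L$ in $(0,E]$. As in Ref. [14], we compare circumferences $L$ and $2L$.

**Lemma 6.** *For $E<2M$ and dyadic $L\to\infty$, $N_L(E)\le C_EL$.*

*Proof.* Choose $E<E_*<2M_1<2M$. By Eq. (15), there is $T_1=C\log L$ with $s(L,T_1)\le1$ and $s(2L,T_1)\le1$. By Lemma 5, both $s(L,T)$ and $s(2L,T)$ are at most $L^Ce^{-M_1T}$ for $T\ge T_1$. Equations (12) and (14) give

$$|s(2L,T)-2s(L,T)|\le L^Ce^{-2M_1T}+2e^{-cL},\qquad T_1\le T\le L.\tag{21}$$

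We convert this into a count using the binomial tail

$$p(x)=\sum_{k\ge an}\binom nkx^k(1-x)^{n-k}=\sum_{an\le j\le n}p_jx^j,\qquad\sum_j|p_j|\le3^n.\tag{22}$$

Fix $\tau$ with $\tau(2M_1-E_*)\ge4$. For $0<E_0\le E_*$, put $a=e^{-\tau E_0}$, $r=e^{-2M_1\tau}$ and $n=\lfloor\sqrt L\rfloor$. Then

$$\sum_j|p_j|r^j\le(r/a)^{an}(1+r+a)^n\le e^{-2an}.$$

Let $\Sigma_L$ be the sum of $p(e^{-\tau E'})$ over the nonzero eigenvalues $E'$ of $H_L$. Applying Eq. (21) at $T=\tau j$ gives $|\Sigma_{2L}-2\Sigma_L|\le1$ for large $L$, uniformly in $E_0$.

Put $\delta=L^{-1/8}$. We have $0\le p\le1$ on $[0,1]$, and the Chernoff bounds give

$$p(e^{-\tau E'})\ge1-e^{-cn\delta^2}\quad(E'\le E_0-\delta),\qquad p(e^{-\tau E'})\le e^{-cn\delta(E'-E_0)}\quad(E'\ge E_0+\delta).$$

The eigenvalues above $E_0+\delta$ contribute at most $e^{-cn\delta^2/2}e^{T_1E_0}s(L,T_1)\le1$ to $\Sigma_L$. Hence

$$(1-e^{-cL^{1/4}})\,N_{2L}(E_0-\delta)\le2N_L(E_0+\delta)+3.$$

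Iterate from a dyadic length so large that the subsequent shifts $2\delta$ sum to less than $E_*-E$. The prefactors have a positive infinite product, so the bound follows. ∎

By Poincaré covariance, $\Omega^\perp\simeq L^2(\mathbb R,dp)\otimes\mathcal K$ with $H=\sqrt{p^2+\mathsf M^2}$. Here $\mathsf M$ is the mass operator on $\mathcal K$. Suppose its spectral subspace for $[0,E']$, with $E'<2M$, has dimension at least $N$. Choose $p_0>0$ and $E$ with $\sqrt{p_0^2+E'^2}<E<2M$.

Take a countable family of bounded, local, positive-time observables, closed under rational linear combinations, whose centered vectors are dense in $\Omega^\perp$. For almost every $p$, their wave functions at $p$ are dense in $\mathcal K$. With $\Theta$ the antilinear time reflection and $A_j^{t,y}$ the translate of $A_j$, put

$$\Gamma^t_{ij}(p)=\int dy\,e^{-ipy}\langle\Theta A_i;A_j^{t,y}\rangle.$$

For almost every $|p|<p_0$, we can choose $A_1,\dots,A_N$ so that $\Gamma^1(p)-e^{-E}\Gamma^0(p)$ is positive definite.

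By Eqs. (16) and (18), the corresponding matrix on the circle, at the allowed momentum nearest to $p$, converges to this one. For large $L$, the min–max principle then gives $N$ eigenvalues of $H_L$ in $(0,E)$ at that momentum. Fatou's lemma and Lemma 6 yield

$$2p_0N\le\liminf_L\frac{2\pi}{L}N_L(E)\le2\pi C_E.$$

Thus the spectral subspace is finite-dimensional. By Lemma 5, $M$ belongs to the support of the Källén–Lehmann measure. Since it is isolated, it carries an atom $Z_\phi>0$. This proves part (a).

## IV. BOUND STATES

We now prove part (b). We define forward matrix elements between bosons at rest, show that without a bound state they satisfy an identity of the free field, and then disprove that identity.

### A. Forward matrix elements

Choose $M'>M$ so that the mass spectrum misses $(M,M')$. Let $\chi(p)$ be smooth, even and equal to 1 near zero. Take its support so small that $\omega(p)=\sqrt{p^2+M^2}<(M+M')/2$ there. With $\Pi$ the projection onto mass $M$, put

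$$e(y)=\Pi\,\chi(P)\,\phi(0,y)\Omega.$$

Let $R$ be a bounded function of the field in the closed unit disc. Inserting $R$ between times $-1$ and $1$ defines an operator $\hat R$. The bound $\|\hat R\|\le\|R\|_\infty$ is inherited from the cylinder. Define

$$k_R(y,y')=\big(e(y),[\hat R-\langle R\rangle e^{-2H}]e(y')\big),$$

$$a^-_R(y)=(e(y),\hat R\Omega),\qquad a^+_R(y)=(\Omega,\hat Re(y)).$$

The next lemma is a Euclidean version of the usual regularity of one-particle matrix elements [20].

**Lemma 7.** *There is $\theta\in(0,1)$ such that, for every $N$,*

$$|k_R(y,y')|\le C_N\|R\|_\infty^{1-\theta}\|R\|_4^{\theta}(1+|y|+|y'|)^{-N}.\tag{23}$$

*The same bound, without $y'$, holds for $a^\pm_R$.*

*Proof.* In Eq. (22), choose $a$ strictly between $e^{-M'}$ and $e^{-(M+M')/2}$. Then $p(e^{-H})\chi(P)\phi(0,y)\Omega$ differs from $e(y)$ by at most $Ce^{-cn}$ in norm.

With this replacement, $k_R$ becomes a combination of third cumulants of $R$ and two sharp-time fields. The fields have Schwartz profiles centered at $y$ and $y'$, and the coefficients have total modulus at most $9^n$.

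Split the profiles into unit pieces, and apply Eq. (18) across the largest spatial gap among the three supports. With Lemma 2(i), this gives, for every $N'$,

$$|k_R(y,y')|\le Ce^{-cn}\|R\|_\infty+C_{N'}9^n\|R\|_4(1+|y|+|y'|)^{-N'}.$$

Optimizing in $n$ proves Eq. (23), with $\theta=c/(c+\log9)$. The proof for $a^\pm_R$ is the same with one field. ∎

We may therefore define

$$\Lambda(R)=\iint k_R,\qquad A_\pm(R)=\int a_R^\pm,\qquad B(R)=\Lambda(R)\langle R\rangle-A_+(R)A_-(R).\tag{24}$$

For a free field, $B(e^{\phi(f)})=0$. We shall use three properties of $\Lambda$ and $A_\pm$.

1. They extend continuously to $L^p$ for $p>4/\theta$. This follows from Eq. (23) by splitting $R$ according to the dyadic size of $|R|$.
2. They depend only on the conditional expectation of $R$ given the exterior of the unit disc, or of any smaller disc inside it. This is true of $\hat R$ itself.
3. $\Lambda$ vanishes on odd functions of $\phi$, and $A_\pm$ vanish on even ones.

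### B. The binding criterion

**Lemma 8.** *Suppose that, for every real Schwartz function $w$, the vector $\phi_0(w)^2\Omega$ has no energy spectrum in $(0,2M)$. Then $B(e^{\phi(f)})=0$ for every real smooth $f$ supported in the open unit disc.*

*Proof.* Choose a real $w$ with $\hat w\in C_c^\infty$ and $w(0)\ne0$. Put

$$w_\ell(y)=w(y/\ell),\qquad t=\ell^{3/2},\qquad X=\phi_{-t}(w_\ell),\qquad Y=\phi_t(w_\ell),$$

and let $\ell\to\infty$. The time $t$ is much larger than the width $\ell$ of the packet, but much smaller than its spreading time $\ell^2$.

For $t/3\le\tau\le2t$, isolation of the mass shell gives

$$e^{-\tau H}\phi_0(w_\ell)\Omega=e^{-M\tau}\int w_{\ell,\tau}(y)e(y)\,dy+O(\sqrt\ell\,e^{-M'\tau}).$$

Here $\hat w_{\ell,\tau}=e^{-\tau(\omega-M)}\hat w_\ell$, so $\|w_{\ell,\tau}-w_\ell\|_\infty\le Ct/\ell^2\to0$.

Let $R=e^{i\phi(f)}$, and let $R_x=e^{i\phi(f_x)}$ be its translate to $x=(s,y)$. Lemma 7 gives, uniformly for $|s|\le t/2$ and $|y|\le\ell$,

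$$\langle XY;R_x\rangle\langle R\rangle-\langle XR_x\rangle\langle YR_x\rangle=e^{-2M(t-1)}\big[w(y/\ell)^2B(R)+o(1)\big].\tag{25}$$

In the doubled theory, define

$$F(u)=X(u)Y(u),\qquad O(v)=\int_{|s|\le t/2,\,|y|\le\ell}e^{i\sqrt2\,v(f_x)}\,dx.$$

Since $e^{i\sqrt2v(f_x)}=R_x(\phi)R_x(-\phi')$, its covariance with $F(u)$ is exactly the left side of Eq. (25). Thus, with $c_w=\int_{-1}^1w^2>0$,

$$\langle F(u);O(v)\rangle=e^{-2M(t-1)}\,t\ell\,\big[c_wB(R)+o(1)\big].\tag{26}$$

Apply the Schwarz inequality for the positive form of Lemma 2(ii) to the centered functions:

$$|\langle F(u);O(v)\rangle|^2\le\langle F(u);F(v)\rangle\,\langle\overline{O(u)};O(v)\rangle.\tag{27}$$

The second factor is at most the variance of $O(v)$, because $u$ and $v$ have the same law. By Eq. (18), this variance is at most $Ct\ell$.

The first factor is half a truncated four-point function. Our spectral hypothesis and Lemma 2(i) give

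$$\langle F(u);F(v)\rangle=\tfrac12\langle X^2;Y^2\rangle-\langle XY\rangle^2\le\tfrac12e^{-4Mt}\langle X^4\rangle\le C\ell^2e^{-4Mt}.$$

Substituting in Eq. (27), we find

$$|c_wB(R)+o(1)|^2\le C\ell/t\longrightarrow0.$$

Hence $B(e^{i\phi(f)})=0$. By $L^p$ continuity, $B(e^{\lambda\phi(f)})$ is entire in $\lambda$. It vanishes on the imaginary axis, and therefore everywhere. ∎

### C. The forward matrix elements are not free

**Lemma 9.** *There is a real smooth $f$, supported in the open unit disc, with $B(e^{\phi(f)})\ne0$.*

*Proof.* Suppose there is none.

**Step 1: removing the interaction locally.** Let $g$ be real, smooth and supported in the open unit disc. Add $(-\nabla^2+m_0^2)g$ to $f$, and shift the field by $g$ in the conditional measure of that disc. By property 2, we obtain

$$B\Big(\exp\big[\phi(f)+z\,\mathrm{Re}\,W(\zeta-1)\big]\Big)=0\tag{28}$$

for $\zeta=e^{i\beta g}$. The constant produced by the shift drops out, since $B$ is quadratic.

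The functions $e^{i\beta g}$ approximate every function of modulus one almost everywhere on the disc. By rapid oscillation, they are therefore weak-$*$ dense in the unit ball of complex $L^\infty$.

If bounded functions $\rho_n$ converge weak-$*$ to $\rho$, then $W(\rho_n)\to W(\rho)$ in each conditional Gaussian $L^2$. This holds because the second-moment kernel is integrable. The exponential bounds after Lemma 1 then give convergence of the exponentials in Eq. (28) in every $L^p$. Hence Eq. (28) holds whenever $|\zeta|\le1$ in the unit disc and $\zeta=1$ outside it.

Let $D$ be the concentric disc of radius $r<1$, and put

$$R_0=e^{-V_D},\qquad\Lambda^0(X)=\frac{\Lambda(R_0X)}{\langle R_0\rangle},\qquad A^0_\pm(X)=\frac{A_\pm(R_0X)}{\langle R_0\rangle}.$$

Take $\zeta=1$ outside $D$ and $\zeta$ small inside. Let $X$ be a real linear combination of $\phi(f)$ and $\mathrm{Re}\,W(\rho)$, with $f$ and the complex function $\rho$ supported in $D$. For small real $\lambda$, Eq. (28) gives $B(R_0e^{\lambda X})=0$.

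Since $A^0_\pm(1)=0$, the first three Taylor coefficients give

$$\Lambda^0(1)=0,\qquad\Lambda^0(X)=0,\qquad\Lambda^0(X^2)=2A_+^0(X)A_-^0(X).$$

By polarization and complex linearity,

$$\Lambda^0(XY)=A^0_+(X)A^0_-(Y)+A^0_+(Y)A^0_-(X).\tag{29}$$

**Step 2: evaluating the identity.** The factor $R_0$ makes the conditional measure in $D$ Gaussian. By property 2, we may replace each observable in Eq. (29) by its expectation under $E^0_{D,h}$, where $h=h_D$. Inside $D$, the field $h$ is smooth, and all its derivatives have all moments.

Define the smooth functions

$$b_\pm(x)=A^0_\pm(h(x)),\qquad g_\pm(x)=A^0_\pm(\sin\beta h(x)).$$

Taking two fields $\phi$ in Eq. (29), and using $\Lambda^0(1)=0$, gives

$$\Lambda^0\big(h(x)h(x')\big)=b_+(x)b_-(x')+b_+(x')b_-(x).\tag{30}$$

Next take $:\!e^{i\beta\phi(x)}\!:$ and $:\!e^{-i\beta\phi(x')}\!:$ with $x\ne x'$. The positive one-point normal-ordering factors cancel from both sides. By property 3,

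$$e^{\beta^2G_D(x,x')}\,\Lambda^0\big(\cos\beta[h(x)-h(x')]\big)=g_+(x)g_-(x')+g_+(x')g_-(x).\tag{31}$$

Both identities hold first after smearing, and then pointwise by continuity.

**Step 3: short distances.** Put $x'=x+\epsilon n$, with $n$ a unit vector. The first factor in Eq. (31) is asymptotic to a positive multiple of $\epsilon^{-2\alpha}$. The second equals

$$-\tfrac12\beta^2\epsilon^2\,\Lambda^0\big((n\cdot\nabla h(x))^2\big)+O(\epsilon^3).$$

Since $\alpha<1$, their product tends to zero. The right side of Eq. (31) therefore vanishes on the diagonal. It is smooth and symmetric in $x,x'$, so it is $O(\epsilon^2)$. Since $\alpha>0$, this forces

$$\Lambda^0\big((n\cdot\nabla h(x))^2\big)=0.$$

Differentiating Eq. (30), we conclude that

$$(n\cdot\nabla b_+(x))\,(n\cdot\nabla b_-(x))=0$$

for all $n$ and all $x\in D$. At each point, one of the two gradients vanishes. Hence one of $b_\pm$ is constant on an open set. Both are analytic and satisfy $\nabla^2b_\pm=m_0^2b_\pm$ with $m_0>0$. So one of them vanishes identically in $D$.

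**Step 4: shrinking the disc.** The value $h(0)$ is the average of $\phi$ over $\partial D$, divided by $I_0(m_0r)$. The Källén–Lehmann representation gives

$$A_\pm(\phi(f))=\frac{Z_\phi}{2M}\int f(s,y)\,e^{-M(1\mp s)}\,ds\,dy.$$

Thus $A_\pm(h(0))\to Z_\phi e^{-M}/2M>0$ as $r\to0$. Lemmas 1 and 2(i) give $\langle R_0\rangle\to1$ and

$$\|(R_0-1)h(0)\|_p\le C_p\,r^{2-\alpha}\sqrt{\log(2/r)}\longrightarrow0.$$

By property 1, both $b_+(0)$ and $b_-(0)$ are nonzero for small $r$. This contradicts Step 3. ∎

Lemmas 8 and 9 show that some vector $\phi_0(w)^2\Omega$ has a nonzero component with energy in $(0,2M)$. This component is even, and its mass is also below $2M$. By part (a), it has a nonzero projection onto an isolated mass shell with $M\le M_b<2M$. This proves part (b) and completes the proof of the Theorem.

## V. CONCLUSION

For $0<\beta^2<4\pi$, the MsGFT has a two-boson bound state at every positive value of $m^2/m_0^2$. In this range, the symmetric-vacuum bound state predicted in Ref. [5] is therefore a property of the exact continuum theory. It remains strictly below the two-boson threshold at intermediate and strong coupling.

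We have no explicit lower bound on the binding energy, so the Gaussian formula for its value remains an approximation. We have also not excluded the degeneracy $M_b=M$, although the two particles are distinguished by their parity under $\phi\to-\phi$.

The Schwinger point $\beta^2=4\pi$ is not covered, because Lemma 1 fails there. Nor is the asymmetric vacuum of Ref. [5]. It requires $m^2<0$, where the positivity behind Eq. (27) is lost.
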